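\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Collisions of branch points and slopes]{Collisions of branch points and slope inequalities:\\ the $d$-gonal locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the slopes $\delta/\lambda$ of complete curves sweeping out the $d$-gonal locus in the moduli space of stable curves. We show that in every genus there are such curves of slope greater than $1/(8\log_2^2d)$. This improves the lower bound of order $1/d$ due to Harris and Morrison. Together with a theorem of Bakker and Grushevsky, it shows that the best bound independent of the genus has order exactly $1/(\log d)^2$. The proof uses the Schwarz lemma and short circuits in graphs to estimate how much a section must vanish where many branch points collide. It applies to covers of any fixed curve.
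\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The goal of this paper is the following result, stated in full as Theorem \ref{gonal-thm}.

\begin{mainthm}[Rough form]
Whatever its genus, a general $d$-gonal curve lies in a complete one-parameter family of stable $d$-gonal curves whose slope is at least a constant times $1/(\log d)^2$. No bound of larger order in $d$ holds in all genera.
\end{mainthm}

Let $Z\subset\Mb_g$ be an irreducible subvariety meeting $M_g$. Its \emph{sweeping slope} $s(Z)$ is the supremum of the numbers $s$ such that a very general point of $Z$ lies on an irreducible curve $B\subset Z$ with $\delta\cdot B>s\,\lambda\cdot B$. It governs the slope inequality satisfied by fibred surfaces with a fibre general in $Z$, and every effective divisor of slope less than $s(Z)$ contains $Z$. See \cite{CFM} for a survey.

The most studied case is that of the $d$-gonal locus $\Mb^1_{g,d}$. For $d=2$ the sweeping slope is $8+4/g$ \cite{CH,X}. For $d=3$ it is $7+6/g$ or $7+20/(3g+1)$ according to the parity of $g$, by work of Stankova \cite{St} and Deopurkar--Patel \cite{DP}. The problem of estimating it for arbitrary $d$ goes back to Harris and Morrison \cite{HMo}. They built sweeping families by moving the branch points of a cover of $\PP^1$, and obtained a lower bound of order $1/d$. To our knowledge this order has not been improved in a way that is independent of $g$.

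For $g\le 2d-2$ the $d$-gonal locus is all of $\Mb_g$. Here Bakker and Grushevsky \cite{BG} have recently shown that the slope has order $1/(\log g)^2$. For the lower bound, they test a divisor against an analytic disc obtained by pinching an annulus, whose modulus is controlled by a theorem of Buser and Sarnak \cite{BS}. That argument does not pass to a proper $d$-gonal locus. Pinching an annulus generally destroys the $g^1_d$, and the estimate for the modulus deteriorates as $g$ grows. Our result is that the logarithmic bound persists nevertheless, with the gonality in place of the genus.

\begin{mainthm}[Sharper form]
For all $g\ge2$ and $d\ge2$,
\[
s(\Mb^1_{g,d})\ \ge\ \frac{1}{8\log_2^2 d}.
\]
Consequently $\inf_g s(\Mb^1_{g,d})$ lies between two positive constant multiples of $1/(\log d)^2$.
\end{mainthm}

Thus a divisor of small slope $s$, in any genus, contains all curves of gonality up to $2^{1/\sqrt{8s}}$, and this is optimal apart from the constant in the exponent (Corollary \ref{divisor-cor}). A similar bound holds for covers of any fixed curve, with any additional fixed ramification (Theorem \ref{hurwitz-thm}).

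We should be clear that the upper bound on the infimum is the case $g=2d-2$ of \cite{BG}. What is proved here is the lower bound. We prove no matching upper bound for an individual genus much larger than $d$.

The idea is as follows. Consider a section of a line bundle on the Hurwitz space which vanishes to order $\tau$ along the singular curves. The count of Harris and Morrison sees this vanishing where two branch points with the same monodromy collide, and such collisions are rare. We show that where \emph{any} $4(d-1)$ branch points collide, the section must vanish to order at least $(d-1)\tau/\log_2^2d$. To see this, we maximize the section over a polydisc. At a maximum the branch points lie on a circle, and they form the edges of a graph whose vertices are the $d$ sheets. This graph has many circuits of length $O(\log d)$. The branch points of a circuit can be drawn to the centre of the circle without meeting the others, and this pinches a loop on the cover. The Schwarz lemma then gives the estimate. Testing a section against a disc that pinches a loop is an idea we share with \cite{BG}. Here the discs stay inside the Hurwitz space, and the Moore bound for graphs does the work of \cite{BS}.

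In \S\ref{review-sec} we fix notation and compare the Hodge degree of a family with the degree of its branch curve. In \S\ref{circuit-sec} we study the collision of the branch points of one circuit, and in \S\ref{cluster-sec} that of an arbitrary cluster. In \S\ref{diagonal-sec} the resulting multiplicities are converted into a bound on degrees. The main results are deduced in \S\ref{main-sec}.

\subsection*{Further developments}
It is natural to ask whether $s(\Mb^1_{g,d})=O(1/(\log d)^2)$ uniformly for $g\ge d$. One may also ask for a version of the lower bound in characteristic $p>d$, where the maximum principle used here is not available.

\section{Hurwitz spaces and their curves: a review}\label{review-sec}

This section collects the standard facts that we need. We work over $\C$. The classes $\lambda$, $\delta=\sum\delta_i$ and $\kappa=12\lambda-\delta$ are normalized as on the moduli stack, and viewed as $\mathbb Q$-Cartier classes on the coarse space $\Mb_g$. Throughout, $d\ge2$ and
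\[
\ell=\log_2 d .
\]

\subsection{The spaces}\label{spaces-sec}
Fix a smooth connected projective curve $X$, a finite set $\Sigma\subset X$, possibly empty, and an integer $b\geq 2$. Let $U\subset X^b$ be the set of $b$-tuples $(z_1,\dots,z_b)$ of distinct points outside $\Sigma$. Consider degree-$d$ covers $f\colon C\to X$, with $C$ smooth and connected, which are simply branched over each $z_i$ and unramified outside $\Sigma\cup\{z_1,\dots,z_b\}$. Their isomorphism classes form a finite \'etale cover of $U$ (see \cite{Fu}, \cite[Ch.~XXI]{ACG}).

Let $H$ be a connected component of this cover. We assume that the genus $g$ of $C$ is at least $2$. Choose a smooth projective compactification $\Hb$ of $H$ on which the branch map and the moduli map extend to morphisms
\[
q\colon\Hb\to X^b,\qquad \Hb\to\Mb_g .
\]
Then $q^{-1}(U)=H$. Pullbacks from $\Mb_g$ are denoted by the same letters. Fix $x_0\in X$ and set
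\[
\eta_0=\sum_{i=1}^b p_i^*[x_0],\qquad \eta=q^*\eta_0 .
\]
The divisor $\eta$ is nef and big, because $q$ is generically finite.

For a sufficiently divisible integer $\tau>0$, $\tau\delta_0$ is an effective Cartier divisor on $\Mb_g$. Consider a family of nodal curves over a disc with coordinate $t$, smooth for $t\neq0$. If the nonseparating nodes of the central fibre have local equations $\xi\xi'=t^{e_1},\dots,\xi\xi'=t^{e_a}$, then
\begin{equation}\label{order-eq}
\operatorname{ord}_{t=0}(\tau\delta_0)=\tau(e_1+\dots+e_a).
\end{equation}
The central fibre need not be stable, since stabilization does not change this sum.

When $X=\PP^1$ and $\Sigma=\emptyset$, we have $b=2g+2d-2$, and the image of $\Hb$ is the $d$-gonal locus $\Mb^1_{g,d}$. It is classical that this locus is irreducible, contains every smooth curve of gonality at most $d$, and equals $\Mb_g$ if $g\le 2d-2$.

\subsection{Hodge degree and branch degree}
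The following is a familiar use of the Hodge index theorem.

\begin{lem}\label{hodge-lem}
If $B\subset\Hb$ is an irreducible curve meeting $H$, then
\[
\lambda\cdot B\le\frac gd\;\eta\cdot B .
\]
\end{lem}

\begin{proof}
We may replace $B$ by a smooth curve mapping onto it. By stable reduction for maps \cite{FP}, we may then assume that there are a smooth surface $S$, a fibration $S\to B$ with reduced nodal fibres, and a morphism $F\colon S\to X$ which restricts to the given covers over the points of $B$ lying in $H$.

Let $L=F^{-1}(x)$ for general $x\in X$. This is a smooth curve, possibly disconnected, with $L^2=0$, and it has degree $d$ over $B$. It is transverse to the finitely many fibres not lying over $H$. Elsewhere $L\to B$ is ramified exactly where $z_i(t)=x$ for some $i$. There $L$ has local equation $\xi^2=x-z_i(t)$, so the ramification is simple. By adjunction,
\[
K_{S/B}\cdot L=\sum_i\deg(z_i\colon B\to X)=\eta\cdot B .
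\]

Let $\omega$ be the pullback to $S$ of the relative dualizing sheaf of the stable model. Then $\omega^2=\kappa\cdot B$ and $K_{S/B}-\omega$ is effective. As $L$ is nef, $\omega\cdot L\le\eta\cdot B$. The class $(2g-2)L-d\omega$ has degree zero on the fibres, so its square is at most zero. Hence
\[
\kappa\cdot B\le\frac{4(g-1)}{d}\;\eta\cdot B .
\]
Now apply the inequality $\kappa\cdot B\ge\frac{4(g-1)}g\,\lambda\cdot B$ of Cornalba--Harris and Xiao \cite{CH,X}, which holds for every family of stable curves with smooth general fibre.
\end{proof}

\section{Collisions, case (i): circuits}\label{circuit-sec}

Here we attach a graph to a cover having some of its branch points on a circle, and describe the degeneration associated with a circuit of the graph.

\subsection{Construction}\label{graph-sec}
Let $y\in H$ correspond to $f\colon C\to X$, and let $J\subset\{1,\dots,b\}$. Suppose that $D=\{|z|\le\rho\}$ is a closed disc in a coordinate chart of $X\setminus\Sigma$, and that
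\begin{equation}\label{circle-eq}
|z_i|=\rho\quad(i\in J),\qquad z_i\notin D\quad(i\notin J).
\end{equation}
Then $f$ is unramified over the interior of $D$. For $i\in J$, exactly two lifts of the radius $[0,z_i]$ end at the ramification point over $z_i$, and they start at distinct points of $f^{-1}(0)$. Their union is an arc, which we call the edge $i$. Distinct edges meet only in $f^{-1}(0)$.

We obtain a graph $\Gamma\subset C$ with $d$ vertices and edge set $J$, which we call the \emph{sheet graph}. It has no loops, but may have multiple edges. A circuit of $\Gamma$ is identified with its set of edges $I\subset J$; two parallel edges form a circuit of length $2$. We call a circuit \emph{nonseparating} if its complement in the surface $C$ is connected.

\begin{lem}\label{delete-lem}
There is a subset $J'\subset J$ with $|J\setminus J'|\le d-1$ such that every circuit contained in $J'$ is nonseparating.
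\end{lem}

\begin{proof}
Let $T\subset X$ be the union of the radii. Since $X\setminus T$ is connected, $f^{-1}(X\setminus T)$ has at most $d$ components. It is dense in $C\setminus\Gamma$, so the latter also has at most $d$ components. If a subgraph contains a separating circuit, then deleting one edge of that circuit merges two components of the complement of the subgraph. This can be done at most $d-1$ times.
\end{proof}

\subsection{Local forms}\label{local-sec}
Fix a nonseparating circuit $I$. For $\zeta\in\C$, define $z(\zeta)$ by
\[
z_i(\zeta)=e^{\zeta}z_i\quad(i\in I),\qquad z_i(\zeta)=z_i\quad(i\notin I).
\]
By \eqref{circle-eq}, $z(\zeta)\in U$ whenever $\re\zeta<0$ or $|\zeta|$ is small. These values of $\zeta$ form a simply connected domain. So $z(\zeta)$ has a unique holomorphic lift $y(\zeta)\in H$ with $y(0)=y$. Let $f_\zeta\colon C_\zeta\to X$ be the corresponding cover.

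We describe it for $\re\zeta<0$. Over the open disc $|z|<\rho$, the only branch points are the $z_i(\zeta)$ with $i\in I$. For real $\zeta$, the monodromy along the $i$-th radius is the transposition of the two ends of the edge $i$. Hence the preimage of this disc consists of $d-|I|$ discs of degree $1$ and one component $A$ of degree $|I|$ with $|I|$ simple ramification points. Since $A$ has Euler characteristic $0$, it is an annulus. Let $w_1,w_2$ be the degrees of its two ends, so that
\[
w_1+w_2=|I|.
\]
For real $\zeta<0$, the annulus retracts onto the preimage in $A$ of the radii $[0,z_i(\zeta)]$, $i\in I$. This preimage is a circle with arcs attached, and the circle varies continuously with $\zeta$ and equals the circuit $I$ at $\zeta=0$. Thus the core of $A$ is nonseparating in $C_\zeta$.

We now write the family as in the theory of admissible covers \cite{HMu}. The part of $f_\zeta$ outside $|z|\le|e^\zeta|\rho$ is the restriction of a fixed, possibly disconnected, cover $C'\to X$. In the coordinate $z''=e^{-\zeta}z$, the part over $|z|<\rho$ is the restriction of a fixed cover $C''\to\PP^1$. The two parts are glued over the ring $|e^\zeta|\rho<|z|<\rho$, where $f_\zeta$ is unramified. On a component of degree $w$ over this ring, take coordinates $\xi$ on $C'$ and $\xi'$ on $C''$ with $\xi^w=z$ and $\xi'^w=1/z''$. For a suitable fixed choice of these roots, the gluing is
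\[
\xi\xi'=e^{\zeta/w}.
\]
Here $w$ is $w_1$, $w_2$ or $1$.

Set $k=w_1w_2$ and $t=e^{\zeta/k}$. Then $y(\zeta)$ depends only on $t$, and the curves $C_\zeta$ extend to a nodal family across $t=0$. The two ends of $A$ give nonseparating nodes, with equations $\xi\xi'=t^{k/w_1}$ and $\xi\xi'=t^{k/w_2}$. The map from the punctured $t$-disc to $H$ also extends to a holomorphic map of the disc to $\Hb$, because its composite with $q$ extends and $q$ is proper, and finite over $U$. Since $1/w_1+1/w_2\ge4/|I|$, formula \eqref{order-eq} gives the following.

\begin{prop}\label{disc-prop}
For each nonseparating circuit $I$ there is an integer $k\geq 1$ such that $y(\zeta)$, $\re\zeta<0$, is a function of $t=e^{\zeta/k}$ extending to a holomorphic map $\{|t|<1\}\to\Hb$. The pullback of $\tau\delta_0$ by this map has order at least $4k\tau/|I|$ at $t=0$.\qed
\end{prop}

\subsection{Weighted circuits}
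The number $4\tau/|I|$ will reappear as a lower bound for the weight of a circuit. We record what this implies for the whole graph.

\begin{lem}\label{weight-lem}
Let $m_i\ge0$, $i\in J$, be real numbers such that $\sum_{i\in I}m_i\ge4\tau/|I|$ for every nonseparating circuit $I$. Then
\[
\sum_{i\in J}m_i\ \ge\ \bigl(|J|-3(d-1)\bigr)\frac{\tau}{\ell^2}.
\]
\end{lem}

\begin{proof}
Call an edge light if $m_i<\tau/\ell^2$. By Lemma \ref{delete-lem}, it suffices to show that $J'$ has at most $2(d-1)$ light edges. Suppose it has more. In the graph formed by the $d$ vertices and these edges, repeatedly remove a vertex of valence at most $2$. The process stops before only one vertex is left, since otherwise there would have been at most $2(d-1)$ edges. What remains is a nonempty graph with all valences at least $3$.

Let $I$ be a shortest circuit of this graph, of length $\gamma\geq 2$. We apply the Moore bound. If $\gamma=2a+1$, there are at least $3\cdot2^a-2$ vertices within distance $a$ of a given vertex. If $\gamma=2a$, there are at least $2^{a+1}-2$ vertices within distance $a-1$ of the ends of a given edge. In both cases $d\ge2^{\gamma/2}$, that is, $\gamma\le2\ell$. But $I\subset J'$ is nonseparating, and
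\[
\sum_{i\in I}m_i<\frac{\gamma\tau}{\ell^2}\le\frac{4\tau}{\gamma},
\]
a contradiction.
\end{proof}

\section{Collisions, case (ii): arbitrary clusters}\label{cluster-sec}

We now show that vanishing along $\delta_0$ forces a large amount of vanishing wherever enough branch points come together, whatever their monodromy. In this section and the next, $N$ and $\tau$ are positive integers, $\tau\delta_0$ is Cartier on $\Mb_g$, and
\begin{equation}\label{section-eq}
0\ne\sigma\in H^0(\Hb,\OO(N\eta)),\qquad \operatorname{div}(\sigma)\ge\tau\delta_0 .
\end{equation}
Let $n=\deg q$, and let
\[
0\neq P\in H^0(X^b,\OO(nN\eta_0))
\]
be the norm of $\sigma$. Its value at a point of $U$ is the product of the values of $\sigma$ on the fibre. Fix $J\subset\{1,\dots,b\}$ with $|J|>3(d-1)$, and put
\[
\nu=\bigl(|J|-3(d-1)\bigr)\tau/\ell^2 .
\]
Let $\Delta_J\subset X^b$ be the diagonal on which the $z_i$, $i\in J$, coincide.

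\subsection{The maximum on a polydisc}
Take a general point of $\Delta_J$. Choose a coordinate disc $|z|<2$ in $X$ centred at the common value of the $z_i$, $i\in J$, and avoiding $\Sigma$, $x_0$ and the other $z_i$. Keep those other points fixed, and let the $z_i$, $i\in J$, vary in this disc. This gives a polydisc $W\subset X^b$ with coordinates $z=(z_i)_{i\in J}$. We write $\|z\|=\max_{i\in J}|z_i|$. As the point is general, $P|_W\ne0$.

The bundle $\OO(\eta_0)$ is trivial on $W$. So $\sigma$ is a holomorphic function on $q^{-1}(W)$, bounded over compact subsets of $W$. For $\epsilon>0$, define a function on the unramified cover $q^{-1}(W\cap U)$ by
\[
v=\log|\sigma|+\epsilon\sum_{\substack{i,i'\in J\\ i<i'}}\log|z_i-z_{i'}| .
\]
The second term serves only to keep the maximum away from the diagonals. For $z\in W\cap U$, let $u(z)$ be the maximum of $v$ on $q^{-1}(z)$, and put $u=-\infty$ on $W\setminus U$. On $W\cap U$, the function $u$ is locally a maximum of finitely many plurisubharmonic functions. It tends to $-\infty$ along $W\setminus U$. Hence it is plurisubharmonic on $W$, and
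\[
\phi_\epsilon(r)=\max_{\|z\|\le e^r}u(z),\qquad r<\log2,
\]
is a finite convex function of $r$.

Fix $r\le0$. By the maximum principle, applied to one variable at a time, the maximum is attained at a point $z$ with $|z_i|=e^r$ for all $i\in J$. This point lies in $U$. Choose $y\in H$ over it with $v(y)=\phi_\epsilon(r)$. Then $y$ satisfies \eqref{circle-eq} with $\rho=e^r$, so it has a sheet graph.

Since $\sigma(y)\ne0$, near $y$ we may regard $v$ as a smooth function of $z$. We give the edge $i$ the weight
\[
m_i=\frac{\partial v}{\partial\log|z_i|}(y).
\]
Moving $z_i$ inward cannot increase $v$ beyond its maximum, so $m_i\ge0$.

\subsection{The weight of a circuit}
The next step is the boundary form of the Schwarz lemma.

\begin{lem}\label{schwarz-lem}
For every nonseparating circuit $I$ of the sheet graph of $y$,
\[
\sum_{i\in I}m_i\ge\frac{4\tau}{|I|}.
\]
\end{lem}

\begin{proof}
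Take $y(\zeta)$, $k$ and $t=e^{\zeta/k}$ as in Proposition \ref{disc-prop}, and consider
\[
h(t)=v(y(\zeta))-v(y)-\frac{4k\tau}{|I|}\log|t|,\qquad 0<|t|<1 .
\]
This function is subharmonic. By \eqref{section-eq} and Proposition \ref{disc-prop}, $\sigma(y(\zeta))$ is holomorphic in $t$ and vanishes to order at least $4k\tau/|I|$ at $0$. The other term of $v$ is bounded above. So $h$ is bounded above near $0$, and extends to a subharmonic function on the disc.

For $\re\zeta<0$ we have $\|z(\zeta)\|\le e^r$, hence $v(y(\zeta))\le v(y)$. Therefore $\limsup_{|t|\to1}h(t)\le0$, and so $h\le0$. For real $\zeta<0$ this says that
\[
\frac{v(y(\zeta))-v(y)}{\zeta}\ge\frac{4\tau}{|I|}.
\]
As $\zeta\to0$, the left side tends to $\sum_{i\in I}m_i$.
\end{proof}

\subsection{Multiplicity of the norm}
Lemmas \ref{schwarz-lem} and \ref{weight-lem} give $\sum_{i\in J}m_i\ge\nu$. Now move all the $z_i$, $i\in J$, outward from $y$ by the factor $e^a$, for small $a>0$. We get
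\[
\phi_\epsilon(r+a)\ge\phi_\epsilon(r)+a\sum_{i\in J}m_i+o(a).
\]
Thus the right derivative of the convex function $\phi_\epsilon$ is at least $\nu$ at every $r\le0$. It follows that
\[
\phi_\epsilon(r)\le\phi_\epsilon(0)+\nu r,\qquad r\le0 .
\]
The numbers $\phi_\epsilon(0)$ are bounded above as $\epsilon\to0$. Passing to the limit at each fixed point of the cover, we find a constant $c$ such that
\[
|\sigma|\le c\,\|z\|^{\nu}
\]
on all $n$ sheets over $\{\|z\|\le1\}\cap U$. Hence $|P|\le c^n\|z\|^{n\nu}$ near the origin of $W$. The polydisc $W$ contains a transversal to $\Delta_J$ at a general point. We have proved:

\begin{prop}\label{cluster-prop}
If $|J|>3(d-1)$, then
\[
\mult_{\Delta_J}P\ \ge\ n\bigl(|J|-3(d-1)\bigr)\frac{\tau}{\ell^2}.\qed
\]
\end{prop}

\section{Diagonals and degrees}\label{diagonal-sec}

The bound of Proposition \ref{cluster-prop} is linear in $|J|$. To get a result independent of the genus, we need a multiplicity quadratic in $b$ along the smallest diagonal. This is supplied by the following lemma. It is a form of the argument of Keel and McKernan \cite{KM} for symmetric divisors on $\Mb_{0,n}$.

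\begin{lem}\label{diagonal-lem}
For $2\le j\le b$, let $\nu_j$ be the minimum of $\mult_{\Delta_J}P$ over all $J$ with $|J|=j$. Then $\nu_j/\bigl(j(j-1)\bigr)$ is nondecreasing in $j$.
\end{lem}

\begin{proof}
Let $2\le j<b$, and choose $J$ with $|J|=j+1$ and $\mult_{\Delta_J}P=\nu_{j+1}$. Work at a general point of $\Delta_J$, using one coordinate on $X$ for all the $z_i$, $i\in J$. The leading term of $P$ normal to $\Delta_J$ is a nonzero homogeneous polynomial $Q$ of degree $\nu_{j+1}$ in the differences of these $z_i$. The ideal of $\Delta_{J\setminus\{i\}}$ is generated by differences not involving $z_i$, and $P$ lies in its $\nu_j$-th power. So does $Q$. Hence $Q$ has degree at most $\nu_{j+1}-\nu_j$ in each variable $z_i$.

For general constants $a_i$, substitute $z_i=1/(t-a_i)$ in $Q$. The result is a nonzero rational function of $t$. Its only poles are at the $a_i$, and each has order at most $\nu_{j+1}-\nu_j$. All differences $z_i-z_{i'}$ vanish to order at least $2$ at $t=\infty$, so the function vanishes there to order at least $2\nu_{j+1}$. Therefore
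\[
2\nu_{j+1}\le(j+1)(\nu_{j+1}-\nu_j),
\]
that is, $(j+1)\nu_j\le(j-1)\nu_{j+1}$.
\end{proof}

\begin{prop}\label{degree-prop}
Suppose $b\ge4(d-1)$. If a section $\sigma$ as in \eqref{section-eq} exists, then
\[
\frac N\tau\ \ge\ \frac{b}{16(d-1)\ell^2}.
\]
\end{prop}

\begin{proof}
Take $j=4(d-1)$. By Proposition \ref{cluster-prop} and Lemma \ref{diagonal-lem},
\[
\nu_b\ \ge\ \frac{b(b-1)}{j(j-1)}\,\nu_j\ \ge\ \frac{b^2}{j^2}\cdot\frac{n(d-1)\tau}{\ell^2}
=\frac{n\,b^2\tau}{16(d-1)\ell^2}.
\]

On the other hand, $P\in H^0(X,\OO(nNx_0))^{\otimes b}$. Given $x\in X$, choose a basis of $H^0(X,\OO(nNx_0))$ whose elements have distinct orders of vanishing at $x$. These orders are at most $nN$. The elements of the product basis have distinct leading monomials at $(x,\dots,x)$, each of degree at most $bnN$. So $P$ has multiplicity at most $bnN$ at this point, and $\nu_b\le bnN$. Comparing the two estimates gives the result.
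\end{proof}

\section{Sweeping families}\label{main-sec}

\subsection{Main results}
We pass from sections to curves by the duality theorem of Boucksom, Demailly, P\u aun and Peternell \cite[Theorem 0.2]{BDPP}. It states that a line bundle on a smooth projective variety which is not pseudo-effective has negative degree on an irreducible curve moving in a covering family.

\begin{thm}\label{hurwitz-thm}
Let $H$ be as in \S\ref{spaces-sec}, and suppose $b\ge4(d-1)$. Then $\Hb$ has a covering family of curves $B$ with
\[
\delta_0\cdot B\ >\ \frac{b}{16\,g\log_2^2d}\;\lambda\cdot B\ >\ 0 .
\]
\end{thm}

\begin{proof}
Choose rational numbers $\alpha,\alpha'$ with
\[
\frac{b}{16d\ell^2}<\alpha<\alpha'<\frac{b}{16(d-1)\ell^2}.
\]
Suppose that $\alpha\eta-\delta_0$ is pseudo-effective. Since $\eta$ is big, $\alpha'\eta-\delta_0$ is big, so a sufficiently divisible multiple of it has a nonzero section. This gives a section as in \eqref{section-eq} with $N/\tau=\alpha'$, contrary to Proposition \ref{degree-prop}.

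By duality there is thus a covering family with $\delta_0\cdot B>\alpha\,\eta\cdot B\ge0$. Its general member meets $H$, so Lemma \ref{hodge-lem} gives
\[
\delta_0\cdot B>\frac{\alpha d}{g}\,\lambda\cdot B\ge\frac{b}{16g\ell^2}\,\lambda\cdot B .
\]
Finally, $12\lambda\cdot B=\kappa\cdot B+\delta\cdot B\geq\delta_0\cdot B>0$.
\end{proof}

For the upper bounds we use \cite[Theorem 1.1]{BG}, in the following form: there is an absolute constant $C$ such that for each $g\geq 2$,
\begin{equation}\label{bg-eq}
s\lambda-\delta\ \text{ is $\mathbb Q$-effective on $\Mb_g$ for some rational }\ s\le \frac{C}{(\log g)^2}.
\end{equation}

\begin{thm}\label{gonal-thm}
For all $g\ge2$ and $d\ge2$, the locus $\Mb^1_{g,d}$ has a covering family of curves $B$ with
\[
\delta\cdot B\ \ge\ \delta_0\cdot B\ >\ \frac{\lambda\cdot B}{8\log_2^2d}\ >\ 0 .
\]
Moreover,
\[
\frac1{8\log_2^2d}\ \le\ \inf_{g\ge2}\,s(\Mb^1_{g,d})\ \le\ \frac{C}{(\log d)^2}.
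\]
\end{thm}

\begin{proof}
If $g\ge d-1$, then $b=2g+2d-2$ satisfies both $b\ge4(d-1)$ and $b>2g$. So Theorem \ref{hurwitz-thm}, with $X=\PP^1$ and $\Sigma=\emptyset$, gives the required family. If $g<d-1$, then $\Mb^1_{g,d}=\Mb_g=\Mb^1_{g,g+1}$. The case just proved, in degree $g+1<d$, then gives a stronger inequality.

For the upper bound on the infimum take $g=2d-2\geq d$, so that $\Mb^1_{g,d}=\Mb_g$. An irreducible curve through a general point meets the divisor in \eqref{bg-eq} nonnegatively. Hence $s(\Mb_g)\le C/(\log g)^2\le C/(\log d)^2$.
\end{proof}

\subsection{Divisors of small slope}
Let $E$ be an effective divisor on $\Mb_g$ of class $a\lambda-\sum b_i\delta_i$, with $a,b_0>0$ and all $b_i\ge0$. Its slope is $a/\min_i b_i$. For $0<s\le1/8$, let $d(s)$ be the largest $d$ such that, in every genus, every such divisor of slope at most $s$ contains $\Mb^1_{g,d}$.

\begin{cor}\label{divisor-cor}
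If $a/b_0\le1/(8\log_2^2d)$, then $E$ contains $\Mb^1_{g,d}$. Moreover, for an absolute constant $C'$,
\[
\bigl\lfloor 2^{1/\sqrt{8s}}\bigr\rfloor\ \le\ d(s)\ \le\ e^{C'/\sqrt s}.
\]
\end{cor}

\begin{proof}
For the curves of Theorem \ref{gonal-thm} we have $E\cdot B\le(a\lambda-b_0\delta_0)\cdot B<0$. So they lie in $E$. This proves the first assertion and the lower bound for $d(s)$. For the upper bound, take $g=\lceil e^{\sqrt{C/s}}\,\rceil$. By \eqref{bg-eq} there is an effective divisor of slope at most $s$ on $\Mb_g$. It does not contain $\Mb^1_{g,d}=\Mb_g$ for any $d\ge g$, so $d(s)<g$.
\end{proof}

\begin{example}
Let $\Phi$ be a Siegel modular form of degree $g\geq 2$, level one and weight $a$, vanishing to order $b_0>0$ at the boundary. Unless it vanishes on all Jacobians, it defines an effective divisor of class $a\lambda-b_0\delta_0$ on $\Mb_g$. Hence if $a/b_0\le1/(8\log_2^2d)$, then $\Phi$ vanishes at the Jacobian of every curve of gonality at most $d$.
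\end{example}

\begin{example}
Take $X=\PP^1$ and $\Sigma=\{\infty\}$, and let $H$ consist of covers totally ramified over $\infty$. Then $b=2g+d-1$. If $2g\ge3(d-1)$, Theorem \ref{hurwitz-thm} shows that the corresponding locus of curves with a point $p$ such that $h^0(\OO(dp))\geq 2$ has sweeping slope at least $1/(8\log_2^2d)$.
\end{example}

\begin{example}
Let $X$ be a fixed elliptic curve and $\Sigma=\emptyset$, so that $b=2g-2$. If $g\ge2d-1$, then $g\geq 3$ and $b/g\geq 4/3$. So the closure in $\Mb_g$ of the image of each component of the space of simply branched degree-$d$ covers of $X$ has sweeping slope at least $1/(12\log_2^2d)$.
\end{example}

\end{document}
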